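\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\ff}{\mathbb F}
\newcommand{\rat}{\mathbb Q}
\newcommand{\integ}{\mathbb Z}
\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\idp}{\mathfrak p}
\newcommand{\calo}{\mathcal O}
\newcommand{\calm}{\mathcal M}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
\newcommand{\GG}{\mathbb G}
\newcommand{\YY}{\mathbb Y}
\newcommand{\Sch}{\mathbf S}
\DeclareMathOperator{\coniveau}{N}
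\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Phantoms in positive characteristic]{On phantom abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazur asked whether an odd-degree cohomology group that looks like the first cohomology of an abelian variety, up to a Tate twist, really is one. Over every finitely generated field of characteristic $p$, we give an affirmative answer for all products of abelian varieties, curves and, when $p>2$, K3 surfaces. No hypothesis is made on algebraic cycles. The main result is a counterpart of Riemann's theorem: a tensor construction on the first cohomology of abelian varieties again comes from an abelian variety, as soon as its Frobenius eigenvalues are algebraic integers of weight one.
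\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the question of which cohomology groups come from abelian varieties. Let $X$ be a smooth projective variety over a finitely generated field $K$. An abelian variety $J/K$ is a \emph{phantom} for $X$ in degree $2n+1$ if, for every prime $\ell\ne\operatorname{char}K$, there is an isomorphism of $\gal(K)$-representations
\begin{equation}\label{E:phantom}
H^1(J_{\bar K},\rat_\ell)\cong H^{2n+1}(X_{\bar K},\rat_\ell(n)).
\end{equation}
The Albanese variety is a phantom in degree one. In general a phantom can only exist if the right-hand side is \emph{effective}, meaning that its Frobenius eigenvalues are algebraic integers. Mazur \cite{Maz} asked for phantoms over number fields when the Hodge numbers force effectivity. Achter, Casalaina-Martin and Vial \cite[Questions 1.2 and 1.4]{ACV1} posed the problem for effective representations over any finitely generated field. The generalized Tate conjecture predicts an affirmative answer.

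Phantoms have so far come from three sources. The first is algebraic cycles: in characteristic zero a phantom exists when $H^{2n+1}$ has geometric coniveau $n$ \cite{ACV1,ACV2}. The second is Riemann's theorem, which attaches a complex abelian variety to a polarized Hodge structure of level one. This yields a phantom for complete intersections \cite{Del72} and, by the theory of absolute Hodge classes \cite{Del82}, for tensor constructions on abelian varieties in characteristic zero. The third is Honda--Tate theory, over finite fields.

Over a function field of characteristic $p$, effectivity is a condition on the Newton polygon, and it holds in many cases where the Hodge numbers would forbid it in characteristic zero. For instance, if $X$ is an abelian variety with slopes $s_1\le\dots\le s_{2g}$, then $H^{2n+1}(X_{\bar K},\rat_\ell(n))$ is effective exactly when $s_1+\dots+s_{2n+1}\ge n$. For $3\le 2n+1\le 2g-3$, no lift of $X$ has Hodge level one in this degree, and the cycles predicted by the generalized Tate conjecture are in general unknown. We show that the phantom exists nonetheless.

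\begin{teoalpha}\label{T:A}
Let $K$ be a finitely generated field of characteristic $p$. Let $X/K$ be a product of abelian varieties, smooth projective curves and, if $p>2$, K3 surfaces. If $H^{2n+1}(X_{\bar K},\rat_\ell(n))$ is effective for one prime $\ell\neq p$, then there is an abelian variety $J/K$ satisfying \eqref{E:phantom} for all primes $\ell\ne p$.
\end{teoalpha}

For example, when $p>2$, the product of a non-ordinary K3 surface and a supersingular elliptic curve has a phantom in degree three. Thus the second cohomology of such a K3 surface is carried by an abelian variety of dimension $22$.

The main ingredient in Theorem \ref{T:A} is the following substitute for Riemann's theorem. We write $\Sch_\lambda$ for the Schur functor attached to a partition $\lambda$.

\begin{teoalpha}\label{T:B}
Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic $p\neq\ell$. Let $V_1,\dots,V_r$ be sub-representations of $H^1(A_{\bar K},\ql)$, let $\lambda_1,\dots,\lambda_r$ be partitions, and let $\chi$ be an $\ell$-adic character of $\gal(K)$. The representation
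\[
W=\chi\otimes \Sch_{\lambda_1}V_1\otimes\dots\otimes \Sch_{\lambda_r}V_r
\]
embeds in $H^1(B_{\bar K},\ql)$ for some abelian variety $B/K$ if and only if it is effective of weight one.
\end{teoalpha}

When a cohomology group is not effective, \cite[Question 1.4]{ACV1} asks for an abelian variety modeling its largest effective sub-representation $\coniveau_\ell^nH^{2n+1}$, the last step of the Tate coniveau filtration.

\begin{teoalpha}[{see Theorem \ref{T:C'}}]\label{T:C}
With $K$ as above, let $A/K$ be an abelian variety of dimension $g$ whose geometric $\ell$-adic monodromy is Zariski dense in $\Sp_{2g}$ for all $\ell\neq p$. For each power $X$ of $A$ and each $n$, there is an abelian variety $J/K$ such that $H^1(J_{\bar K},\rat_\ell)\cong\coniveau_\ell^nH^{2n+1}(X_{\bar K},\rat_\ell(n))$ for all $\ell\ne p$.
\end{teoalpha}

The idea of the proof is as follows. We place the given abelian varieties in a moduli space. Over the basic locus of that space everything is isogenous to a power of a CM abelian variety, and the phantom can be written down by linear algebra. Using Hasse invariants, we degenerate a complete curve through the generic point of the relevant stratum to a reducible curve in the basic locus. On this special fiber the phantom is constant up to isogeny along each component, and all of its monodromy comes from the gluing at the nodes. Effectivity says exactly that its $p$-divisible group extends over the degenerating family. The Serre--Tate theorem then carries the phantom to the generic fiber.

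The closest precedent for Theorem \ref{T:B} is the work of B\"ultel \cite{Bul1,Bul2}. He constructs abelian varieties in characteristic $p$ with monodromy that cannot occur over $\mathbb C$, by means of auxiliary Shimura varieties attached to groups with many compact real factors. In contrast, Theorem \ref{T:B} starts from an arbitrary abelian variety, and its hypothesis is necessary as well as sufficient. Related maps between special fibers of Shimura varieties, for groups that are inner forms of each other, are the subject of \cite{vHS}. The idea of extending an abelian scheme off a curve by combining Dieudonn\'e theory, the Serre--Tate theorem and algebraization is due to Krishnamoorthy and P\'al \cite{KP}. Reaching the supersingular locus through boundaries of strata is Oort's method \cite{Oo01}. For abelian threefolds of $p$-rank one, correspondences with curves appear in recent work of Li \cite{Li}, and we claim no priority in that case.

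Our construction gives the phantom, but not a correspondence inducing \eqref{E:phantom}. It does not bear on Mazur's question over number fields, and it does not in general reach sub-representations cut out by exotic Tate classes (Remark \ref{R:limits}).

\medskip
\noindent\textbf{Outline.}
Section \ref{S:1} reduces the construction of a phantom to embedding a representation in the first cohomology of some abelian variety. Section \ref{S:2} contains the deformation argument, in the form of a general criterion (Theorem \ref{T:crit}). Section \ref{S:3} produces the curves to which the criterion applies. Theorem \ref{T:B} is proved in Section \ref{S:4}, Theorem \ref{T:A} in Section \ref{S:5}, and Theorem \ref{T:C} in Section \ref{S:6}.

\medskip
\noindent\textbf{Conventions.}
From now on $K$ is finitely generated over $\ff_p$, and $\ell\ne p$ unless stated otherwise. A \emph{model} of $K$ is a smooth integral $\ff_p$-variety with function field $K$; we shrink models freely. We write $H^i(X)$ for $H^i(X_{\bar K},\rat_\ell)$. Frobenius elements are geometric, Dieudonn\'e theory is contravariant, and $\mu_{p^\infty}$ has slope $1$. By the \emph{Tate--Zarhin--Mori theorem} we mean that, for an abelian variety $A/K$, the representation $H^1(A)$ is semisimple with endomorphism algebra $\End(A)^{\rm op}\otimes\rat_\ell$ \cite[Ch.~XII]{MB}. By the \emph{Serre--Tate theorem} we mean that, across a nilpotent thickening in characteristic $p$, deforming an abelian scheme is equivalent to deforming its $p$-divisible group \cite[Thm.~1.2.1]{Katz}.

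\section{Phantoms and abelian representations}\label{S:1}

This section collects the formal properties of representations occurring in the first cohomology of abelian varieties. The main point is Proposition \ref{P:exact}, which turns an embedding into an isomorphism valid for all $\ell$.

\subsection{Abelian representations}

\begin{dfn}
An $\ell$-adic representation $V$ of $\gal(K)$ is \emph{effective of weight one} if it is lisse on a model of $K$ and, at each closed point $x$ with residue field of order $q_x$, the Frobenius eigenvalues are algebraic integers all of whose conjugates have absolute value $q_x^{1/2}$. It is \emph{abelian} if $V\otimes\ql$ embeds in $H^1(B)\otimes\ql$ for some abelian variety $B/K$.
\end{dfn}

Abelian representations are semisimple and effective of weight one.

Let $E\subset\ql$ be a CM field. If an order of $E$ acts on an abelian variety $A$, then $H^1(A)$ is free over $E\otimes\rat_\ell$; its rank is called the \emph{rank} of $A$. We put $H^1_E(A)=H^1(A)\otimes_{E\otimes\rat_\ell}\ql$. Polarizations of such an $A$ are always required to induce complex conjugation on $E$; they exist by \cite[Lem.~9.2]{Kot}. If the order is maximal at $p$, then $A[p^\infty]=\prod_{\idp\mid p}A[\idp^\infty]$. We count the slopes of $A[\idp^\infty]$ with their multiplicities divided by $[E_\idp:\rat_p]$, so that their number is the rank of $A$. Over $\ff_q$, the $E$-linear characteristic polynomial of Frobenius lies in $E[t]$ and is the same in all realizations. If $\alpha_j$ are its roots and $v$ extends the $\idp$-adic valuation, then
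\begin{equation}\label{E:slopes}
\text{the slopes of }A[\idp^\infty]\text{ are the numbers } v(\alpha_j)/v(q).
\end{equation}

\begin{lem}\label{L:coeff}
Let $V$ be an abelian $\ql$-representation. For every sufficiently large CM field $E\subset\ql$, there is an abelian variety $A/K$ with an action of $\calo_E$ such that $V\cong H^1_E(A)$.
\end{lem}

\begin{proof}
By the Tate--Zarhin--Mori theorem, $V$ is the image of an idempotent of $\End(B)\otimes\ql$ for some $B/K$. The center of $\End(B)\otimes\rat$ is a product of totally real and CM fields, and every Brauer class of a number field is split by a cyclotomic extension. Hence $\End(B)\otimes E$ is a product of matrix algebras over $E$ when $E$ is large, and our idempotent is conjugate to one in $\End(B)\otimes E$. Let $A$ be the image of a multiple of the latter, acting on $B\otimes\calo_E$.
\end{proof}

\begin{lem}\label{L:perm}
\begin{enumerate}
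\item A representation that becomes abelian over a finite extension of $K$ is abelian.
\item Let $\WW$ be a lisse $\rat_\ell$-sheaf on a scheme $U$ of finite type over $\ff_p$. Let $L$ be a finitely generated field and $\spec L\to U$ a morphism with image $u'$. Suppose that $\WW|_L\cong H^1(B)$ for an abelian variety $B/L$. Then $\WW_u$ is an abelian representation of $\gal(\kappa(u))$ for every $u$ in the closure of $u'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For a separable extension, a representation embeds in the induction of its restriction, and the induction of $H^1(B)$ is $H^1$ of the Weil restriction of $B$. For a purely inseparable extension, a Frobenius twist of $B$ is isogenous to $B$ and defined over $K$.

(b) Suppose $u\ne u'$. Choose a normal variety with function field $L$, proper over the closure of $u'$. After a normalized blow-up it has a point of codimension one over $u$. By the N\'eron--Ogg--Shafarevich criterion $B$ has good reduction there, so we may replace $L$ by the residue field of that point. We are reduced to $u=u'$. Now spread $B$ out over a normal $\kappa(u)$-variety with function field $L$, specialize at a closed point, and apply (a).
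\end{proof}

\subsection{The abelian part of cohomology}

\begin{pro}\label{P:exact}
Let $X/K$ be a smooth projective variety, and set $H=H^{2n+1}(X)(n)$. There is an abelian variety $J/K$ such that, for every $\ell\ne p$, the representation $H^1(J)\otimes\ql$ is the direct sum of the abelian Jordan--H\"older constituents of $H\otimes\ql$.
\end{pro}

\begin{proof}
In this proof we also allow $\ell=p$. In that case $H$ and $H^1(B)$ denote the overconvergent $F$-isocrystals given by crystalline cohomology on a model $S$ of $K$ \cite{Laz}; they have the same Frobenius polynomials as their $\ell$-adic counterparts \cite{KM}. We use the following consequence of the theory of weights, valid for all $\ell$ (see \cite{Del80} and \cite[\S\S3.4--3.5]{DA}). If $V$ and $V'$ are pure of the same weight, then $\dim\Hom(V^{\rm ss},V'^{\rm ss})$ is the order of the pole of $L(S,V^\vee\otimes V',t)$ at $t=p^{-\dim S}$.

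Let $B/K$ be simple, let $D=\End(B)\otimes\rat$, let $E$ be its center, and write $[D:E]=e^2$. For each $\tau:E\to\ql$, the $\tau$-eigenspace of $H^1(B)\otimes\ql$ has the form $V_\tau^{\oplus e}$. The Frobenius polynomials of $V_\tau$ are the images under $\tau$ of polynomials in $E[t]$ that are independent of $\ell$ and $\tau$. For $\ell\ne p$, the $V_\tau$, as $B$ and $\tau$ vary, are the distinct irreducible abelian representations. The formula for the order of the pole shows that $V_\tau$ is also irreducible for $\ell=p$, and that its multiplicity $m$ in $H\otimes\ql$ is independent of $\ell$ and $\tau$. It suffices to show that $e\mid m$, for then we can take $J=\prod_BB^{m/e}$.

The index $e$ is the least common multiple of the local indices $e_v$ of $D$. Let $v$ be a finite place, above $\ell$ and induced by $\tau$. The endomorphism algebra of $H^1(B)$ is $D^{\rm op}\otimes\rat_\ell$; for $\ell=p$ this follows from de Jong's theorem \cite[Thm.~2.6]{dJ98}. So the simple object with $\rat_\ell$-coefficients that contains $V_\tau$ contains it exactly $e_v$ times. Since $H$ has $\rat_\ell$-coefficients, $e_v\mid m$.

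Finally, suppose $e_v=2$ for a real place $v$, and take $\ell\neq p$. Then $D$ is a definite quaternion algebra, and the Rosati involution is its canonical involution. The polarization form on $V_\tau\otimes\ql^{\,2}$ is therefore the product of an alternating form on $\ql^{\,2}$ and a symmetric form $V_\tau\otimes V_\tau\to\ql(-1)$. By hard Lefschetz, $H$ carries a perfect alternating form with values in $\rat_\ell(-1)$, and hence so does $H^{\rm ss}$. The multiplicity space of $V_\tau$ is thus symplectic, and $m$ is even.
\end{proof}

\section{Phantoms via deformation}\label{S:2}

In this section we show that a phantom which is given by linear algebra along a suitable complete curve exists everywhere. The precise statement is Theorem \ref{T:crit}.

\subsection{Hermitian systems}\label{S:herm}
By an \emph{$F$-isocrystal} we now mean a direct summand $\mathcal E$ of $M[1/p]$, where $M$ is a finite locally free crystal, together with an isomorphism $F^*\mathcal E\to\mathcal E$. The unit object is denoted $\mathbf 1$. Let $E$ be $\rat$ or a CM field, let $U$ be a scheme of finite type over $\ff_q$, and let $U_0\subseteq U$ be a closed subset. A \emph{test scheme} is a point or a smooth connected curve over an algebraically closed field, equipped with a morphism to $U$ whose image lies in $U_0$.

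\begin{dfn}\label{D:herm}
A \emph{hermitian system} $\LL$ on $(U,U_0)$ consists of:
\begin{enumerate}
\item a lisse $\rat_\ell$-sheaf $\LL_\ell$ on $U$ with an action of $E$, such that $\gal(\kappa(u))$ acts on its stalk through a finite quotient for every $u\in U_0$;
\item an $F$-isocrystal $\LL_p$ on $U$ with an action of $E$ and a perfect hermitian form with values in $E\otimes\mathbf 1$;
\item for each test scheme $\Sigma$, a finite projective $\calo_E[1/p]$-module $\Lambda(\Sigma)$ with a totally positive definite $E$-valued hermitian form, and $E$-linear isomorphisms
\[
\Lambda(\Sigma)\otimes\rat_\ell\cong\LL_\ell|_\Sigma,\qquad \Lambda(\Sigma)\otimes\mathbf 1\cong\LL_p|_\Sigma,
\]
the second being an isometry.
\end{enumerate}
For every morphism $\Sigma'\to\Sigma$ of test schemes, the data (c) on $\Sigma'$ are required to be the pull-back of those on $\Sigma$. In particular $\Lambda(\Sigma')=\Lambda(\Sigma)$.
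\end{dfn}

Hermitian systems admit tensor products over $E$. They also admit Schur functors. Indeed, $\Sch_\lambda$ is the image of an idempotent in the rational group algebra of a symmetric group, which can be chosen self-adjoint, and we apply this idempotent to the tensor powers of $\LL_\ell$, $\LL_p$ and $\Lambda(\Sigma)$.

Given in addition a polarized abelian variety $B_0/\ff_q$ with an action of $\calo_E$, we set
\begin{equation}\label{E:W}
\WW_\ell=H^1(B_0)\otimes_E\LL_\ell,\qquad \WW_p=H^1_{\rm cris}(B_0)\otimes_E\LL_p .
\end{equation}

Next let $Z$ be an integral projective variety of dimension $d\ge1$ over an algebraically closed field $\Omega\supset\ff_q$. Let $h_1,\dots,h_m$ be sections of an ample line bundle with no common zero. For an integral closed subvariety $C$ of positive dimension, let $j(C)$ be the least $j$ with $h_j|_C\ne0$, and put $\partial C=C\cap\{h_{j(C)}=0\}$. Define
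\begin{equation}\label{E:D}
D_0=Z,\qquad D_{i+1}=\bigcup_{C\text{ a component of }D_i}\partial C .
\end{equation}
Then $D_i$ has pure dimension $d-i$, so that $D_{d-1}$ is a complete curve.

\begin{teo}\label{T:crit}
Let $Z^\circ\subseteq Z$ be an open subset containing $D_{d-1}$, and let $\phi:Z^\circ\to U$ be a morphism. Assume that $\phi(D_{d-1})\subseteq U_0$, and that the slopes of $\phi^*\WW_p$ at the generic point of $Z$ lie in $[0,1]$. Then the representation $\WW_{\ell,u}$ is abelian for every $u\in\phi(Z^\circ)$.
\end{teo}

The proof is given in \S\ref{S:proofcrit}, after two lemmas.

\subsection{A degenerating family of curves}

\begin{lem}\label{L:degen}
There exist an algebraically closed field $\Omega'\supseteq\Omega$, a point $y_0\in Z(\Omega)$, and an integral closed surface $T\subseteq Z_{\Omega'}\times\mathbb A^1$ containing $\{y_0\}\times\mathbb A^1$, such that $T\to Z$ is dominant and the fiber $T_0$ over $0\in\mathbb A^1$ maps into $D_{d-1}$.
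\end{lem}

\begin{proof}
Truncate the list $h_1,\dots,h_m$ at the first index where the common zero locus $\mathrm{Bs}$ becomes finite. This does not change \eqref{E:D}, and $\mathrm{Bs}$ is nonempty by ampleness. Fix $y_0\in\mathrm{Bs}$. Let $\Omega'$ be an algebraic closure of $\Omega(a_{ij})$, for indeterminates $a_{ij}$ with $1\le i\le d-1$ and $1\le j\le m$.

Let $v$ be the valuation on an algebraic closure of $\Omega'((t))$, normalized by $v(t)=1$. A point $y$ of $Z$ with values in this field extends to the valuation ring. Write $v_C(y)$ for the valuation of the pull-back of the ideal of $C$. By the Nullstellensatz, there is an integer $M\geq 1$ such that, for each of the finitely many $C$ occurring in \eqref{E:D} and every $y$,
\begin{equation}\label{E:null}
\max_{C'\text{ a component of }\partial C}v_{C'}(y)\ \ge\ \tfrac1M\min\bigl(v_C(y),\,v(h_{j(C)}(y))\bigr).
\end{equation}
Put $N_i=(mM)^{d-i}$, and let $\Gamma\subseteq Z_{\Omega'(t)}$ be the common zero locus of the sections
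\[
g_i=\sum_{j=1}^m a_{ij}\,t^{jN_i}h_j,\qquad 1\le i\le d-1 .
\]
Then $\Gamma$ contains $y_0$, and all of its components have positive dimension. The coefficients of the $g_i$ are algebraically independent over $\Omega$. Hence $\Gamma\setminus\mathrm{Bs}$ is a base change of the generic fiber of $I\to\mathbb A^{m(d-1)}$, where the incidence variety $I$ is a vector bundle over $Z\setminus\mathrm{Bs}$. It follows that every component of $\Gamma$ dominates $Z$. Let $T$ be the closure of a component through $y_0$.

Each closed point of $T_0$ is the reduction of a point $y$ as above with $g_i(y)=0$ for all $i$. We claim that for $1\le i\le d$ there is a component $C$ of $D_{i-1}$ with $v_C(y)\ge mN_i$. This is clear for $i=1$. Suppose it holds for some $i<d$. In the equation $g_i(y)=0$, the terms with $j<j(C)$ have valuation at least $(m+1)N_i$, since those $h_j$ vanish on $C$. The terms with $j>j(C)$ have valuation at least $(j(C)+1)N_i$. Therefore $v(h_{j(C)}(y))\ge N_i$, and \eqref{E:null} gives a component $C'$ of $D_i$ with $v_{C'}(y)\ge N_i/M=mN_{i+1}$. This proves the claim.

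The case $i=d$ shows that $T_0$ maps into $D_{d-1}$. In particular $\dim T_0\le1$, so $T$ is a surface.
\end{proof}

\subsection{Lattices in isocrystals}
We use de Jong's theorem \cite[Main Thm.~1]{dJ95}: on a smooth variety over a perfect field, the crystalline Dieudonn\'e functor $\mathbb D$ is an anti-equivalence between $p$-divisible groups and finite locally free crystals equipped with maps $F$ and $V$ satisfying $FV=p$ and $VF=p$. The modification procedure in the next proof is modeled on the Demazure resolutions of \cite{BS}.

\begin{lem}\label{L:lattice}
Let $T$ be an integral surface over an algebraically closed field $\Omega$, and let $\mathcal E$ be an $F$-isocrystal on $T$ whose generic slopes lie in $[0,1]$. There exist a projective alteration $T'\to T$, with $T'$ smooth, and a $p$-divisible group $\GG$ on $T'$ such that $\mathbb D(\GG)[1/p]\cong\mathcal E|_{T'}$.
\end{lem}

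\begin{proof}
By resolution of singularities we may assume that $T$ is smooth. Let $\kappa$ be an algebraic closure of $\Omega(T)$; all alterations below have function field contained in $\kappa$. For a finite locally free crystal $M$, write $M_\kappa$ for its value on $W(\kappa)$. A map $M[1/p]\to M'[1/p]$ is integral as soon as it sends $M_\kappa$ into $M'_\kappa$, because the functions on $T$ embed in $\kappa$.

We claim that, after an alteration, every lattice $N\subset M_\kappa[1/p]$ has the form $M'_\kappa$ for a locally free crystal $M'$ with $M'[1/p]=M[1/p]$. By scaling and induction we may assume $pM_\kappa\subseteq N\subseteq M_\kappa$. The quotient $M_\kappa/N$ is a $\kappa$-point of a Grassmannian of the vector bundle $M_T$. After an alteration it extends to a locally free quotient $M_T\to Q$.

Let $\varphi:T'\to T$ be the finite $\Omega$-morphism with $\calo_{T'}=\calo_T^{1/p}$. Locally, lift it to a morphism $\tilde\varphi:\tilde T'\to\tilde T$ of smooth formal schemes over $W(\Omega)$. Consider
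\[
\tilde\varphi^*\ker\bigl(M(\tilde T)\to Q\bigr)=\ker\bigl((\varphi^*M)(\tilde T')\to\varphi^*Q\bigr).
\]
This module is locally free and contains $p\cdot(\varphi^*M)(\tilde T')$. It is stable under the connection, because $d\tilde\varphi$ is divisible by $p$, and the induced connection is still topologically quasi-nilpotent. It therefore defines a crystal. The right-hand side shows that these local crystals do not depend on the choices, so they glue to the required $M'$ on $T'$.

Now write $\mathcal E=\epsilon M[1/p]$ for an idempotent $\epsilon$. By the Dieudonn\'e--Manin classification, $\mathcal E_\kappa$ contains a lattice $N_1$ stable under $F$ and $pF^{-1}$. Apply the claim to $N_1\oplus N_2$, where $N_2$ is any lattice in the kernel of $\epsilon$. Then $\epsilon$ is integral on $M'$, so $\epsilon M'$ is locally free, and $F$ and $pF^{-1}$ are integral on it. De Jong's theorem provides $\GG$.
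\end{proof}

\subsection{Proof of the criterion}\label{S:proofcrit}

\begin{proof}[Proof of Theorem \ref{T:crit}]
Take the surface $T$ of Lemma \ref{L:degen}. Since $T\to\mathbb A^1$ is proper, there is an open neighborhood $P$ of $0$ over which $T$ maps into $Z^\circ$, and we restrict to it. Apply Lemma \ref{L:lattice} to $\WW_p$, blow up points, and replace $P$ by the Stein factorization. We arrive at the following data over $\Omega'$:
\begin{itemize}
\item a projective morphism $T\to P$ with connected fibers, from a smooth surface to a smooth curve, and a dominant morphism $T\to Z^\circ$;
\item a $p$-divisible group $\GG$ on $T$ with $\mathbb D(\GG)[1/p]=\WW_p|_T$;
\item a point $0\in P$ whose reduced fiber $Y$ has strict normal crossings and maps into $U_0$;
\item a smooth connected curve $\Sigma_0\to T$, finite over $P$, which is contracted to the point $y_0$.
\end{itemize}
As $y_0\in D_{d-1}$, the curve $\Sigma_0$ is a test scheme. The polarization of $B_0$ and the hermitian form on $\LL_p$ define a perfect pairing $\WW_p\otimes\WW_p\to\mathbf 1(-1)$, and hence a quasi-isogeny $\psi:\GG\to\GG^\vee$.

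\medskip
\noindent\textbf{Step 1.} \emph{There is a polarized abelian scheme $B_Y$ over $Y$ with $B_Y[p^\infty]\cong\GG|_Y$ and $H^1(B_Y/Y)\cong\WW_\ell|_Y$, whose polarization induces a multiple of $\psi$.}

Let $\Sigma\to T$ be a test scheme. Serre's construction gives an abelian variety up to $p$-power isogeny
\[
B_0^{\Lambda(\Sigma)}=\underline{\Hom}_{\calo_E}(\Lambda(\Sigma),B_0),
\]
whose first cohomology is $H^1(B_0)\otimes_{E}\Lambda(\Sigma)_\rat$. The hermitian form gives it a rational multiple of a polarization, as one sees in an orthogonal basis. By Definition \ref{D:herm}(c) and de Jong's theorem, its $p$-divisible group is canonically quasi-isogenous to $\GG|_\Sigma$ over $\Sigma$, compatibly with $\psi$. There is thus a unique abelian scheme $B_\Sigma/\Sigma$ in the $p$-power isogeny class for which this quasi-isogeny is an isomorphism $B_\Sigma[p^\infty]\cong\GG|_\Sigma$. It comes with an isomorphism $\theta_\Sigma:H^1(B_\Sigma/\Sigma)\cong\WW_\ell|_\Sigma$. All of this commutes with pull-back of test schemes.

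Apply the construction to the components and the nodes of $Y$. Multiply $\psi$ and the rational polarizations by one positive integer, so that $\psi$ is an isogeny on $T$ and we have true polarizations on the components. At a node $y$, the fibers of the abelian schemes on the two branches are both identified with $B_y$, compatibly with all the structure. Since $Y$ is obtained by gluing its components at the nodes, these polarized abelian schemes glue. So do the identifications of their $p$-divisible groups, and the isomorphisms $\theta_\Sigma$.

\medskip
\noindent\textbf{Step 2.} \emph{Let $R=\widehat\calo_{P,0}$. Then $B_Y$ extends to an abelian scheme $\mathcal B$ over $T_R$, and there is an isomorphism $\theta:H^1(\mathcal B/T_R)\cong\WW_\ell|_{T_R}$ extending that of Step 1.}

By the Serre--Tate theorem, $(\GG,\psi)$ determines compatible deformations of $B_Y$ and its polarization over the infinitesimal neighborhoods of $Y$ in $T$. Pulling back the Poincar\'e bundle by the graph of the polarization gives compatible relatively ample line bundles. As $T_R$ is projective over $R$, Grothendieck's existence theorem algebraizes the formal abelian scheme and its group law. The result is an abelian scheme near $Y$, hence over all of $T_R$ by properness. The isomorphism of Step 1 extends because $\pi_1(Y)=\pi_1(T_R)$.

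\medskip
\noindent\textbf{Step 3.} \emph{The generic fiber of $(\mathcal B,\theta)$ descends to a finitely generated field.}

Let $R'$ be the completed local ring of $\Sigma_0$ at a point above $0$. The abelian schemes $\mathcal B|_{R'}$ and $B_{\Sigma_0}|_{R'}$ have the same special fiber and the same $p$-divisible group. They are therefore isomorphic, by the Serre--Tate theorem. Under this isomorphism $\theta$ agrees with $\theta_{\Sigma_0}$, since it does so at the closed point.

Let $C$ be the fiber of $T\to P$ over an algebraic closure $\Omega''$ of the fraction field of $R'$. It is a connected proper curve, with a point $s\in C(\Omega'')$ coming from $\Sigma_0$. We have just shown that $\theta_s$ is induced by a quasi-isogeny between $\mathcal B_s$ and $B_0^{\Lambda(s)}$. Choose a finitely generated subfield $L\subset\Omega''$ over which $C$, $s$, the morphism $C\to U$, the abelian scheme $\mathcal B|_C$ and this quasi-isogeny are all defined. By Definition \ref{D:herm}(a), we may enlarge $L$ so that $\gal(L)$ acts trivially on $\LL_{\ell,s}$. Then $\theta_s$ is $\gal(L)$-equivariant.

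By Step 2, $\theta_s$ is also equivariant for $\pi_1(C,s)$. The images of these two groups generate the fundamental group of the model $C_L$. Hence $H^1(\mathcal B/C_L)\cong\WW_\ell|_{C_L}$.

\medskip
A generic point of $C_L$ has the same image in $U$ as the generic point of $Z$. The theorem now follows from Lemma \ref{L:perm}(b).
\end{proof}

\section{Curves in the basic locus}\label{S:3}

In this section we verify the geometric hypothesis of Theorem \ref{T:crit} on moduli spaces of abelian varieties with an action of a CM field. The prime $p$ may ramify in that field, so these spaces can be singular. For this reason we only use the Serre--Tate theorem and the stratification of the Siegel moduli space.

\subsection{The moduli space and its basic locus}\label{S:moduli}
Fix a CM field $E$ such that $\idp\ne\bar\idp$ for all primes $\idp\mid p$. Fix an order $\calo\subset E$, stable under conjugation and maximal at $p$. Fix polarized abelian varieties $A_1^0,\dots,A_r^0$ over $\ff_q$, each of rank one for an action of $\calo_E$. Finally, fix positive integers $n_1,\dots,n_r$, and an integer $N\ge3$ dividing $q-1$.

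Let $\calm/\ff_q$ be the moduli scheme of $r$-tuples of principally polarized abelian schemes $A_i$, each with a level $N$ structure and an action of $\calo$ of rank $n_i$, such that
\begin{equation}\label{E:dim}
\dim A_i[\idp^\infty]=n_i\dim A_i^0[\idp^\infty]\qquad\text{for all $i$ and all }\idp\mid p .
\end{equation}
Taking the product of the $A_i$ defines a finite morphism from $\calm$ to a Siegel moduli space $\mathcal A_{g,N}$. A point is \emph{basic} if all the $A_i[\idp^\infty]$ are isoclinic. The basic points form a closed subset $\calm_0$.

In both the $\ell$-adic and the crystalline realization, set
\[
\LL_i=\mathcal{H}om_E\bigl(H^1(A_i^0),H^1(A_i/\calm)\bigr).
\]
This carries the hermitian form $(f,f')\mapsto f'^\dagger f$, where $\dagger$ is the adjoint for the polarizations. For a test scheme $\Sigma$ over $\calm_0$, set $\Lambda_i(\Sigma)=\Hom_\calo(A_{i,\Sigma},A^0_{i,\Sigma})[1/p]$.

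\begin{lem}\label{L:basic}
These data form a hermitian system on $(\calm,\calm_0)$.
\end{lem}

\begin{proof}
Let $u\in\calm_0$, and take a model of $\kappa(u)$ mapping to $\calm_0$. By \eqref{E:dim}, $A_i[\idp^\infty]$ and $A_i^0[\idp^\infty]$ have the same single slope there. By \eqref{E:slopes}, the Frobenius eigenvalues on $\LL_{i,\ell}$ have absolute value one at every place. They are therefore roots of unity, of bounded degree and hence of bounded order. Frobenius elements act semisimply, so by Chebotarev's theorem the image of $\gal(\kappa(u))$ has finite exponent, and thus is finite.

The Tate--Zarhin--Mori theorem now shows that, at each geometric point $y$ of $\calm_0$, the module $\Lambda_i(y)$ has rank $n_i$ and $A_{i,y}$ is $E$-linearly isogenous to $(A_i^0)^{n_i}$. This gives the two trivializations at $y$. The form on $\Lambda_i(y)$ is totally positive by positivity of the Rosati involution.

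Let $\Sigma$ be a test curve. The Galois group of its function field acts on the homomorphisms over the geometric generic point through a finite group. This action is trivial modulo $N$ because of the level structure, hence trivial. All these homomorphisms therefore extend over $\Sigma$. Specialization to a point $y$ of $\Sigma$ is injective, and its cokernel has no torsion prime to $p$. Comparing ranks gives $\Lambda_i(\Sigma)=\Lambda_i(y)$.
\end{proof}

\subsection{Saturated subsets}
Fix an algebraically closed field $\Omega\supset\ff_q$. Two points of $\calm$ with values in an algebraically closed field $\Omega'\supseteq\Omega$ are \emph{equivalent} if the corresponding groups $A_i[p^\infty]$ are isomorphic, compatibly with the actions and the polarizations. A constructible subset $\mathcal S\subseteq\calm_\Omega$ is \emph{saturated} if each $\mathcal S(\Omega')$ is a union of equivalence classes. Saturated subsets are stable under Boolean operations.

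\begin{lem}\label{L:sat}
If $\mathcal S$ is saturated, then so is its closure, and so is the union of the $e$-dimensional components of its closure, for each $e$.
\end{lem}

\begin{proof}
Let $y,y'\in\calm(\Omega')$ be equivalent. The Serre--Tate theorem gives an isomorphism between the spectra of the completed local rings of $\calm_{\Omega'}$ at $y$ and at $y'$, which matches the universal $p$-divisible groups with their structure. It therefore matches the preimages of $\mathcal S$. By flatness it also matches the preimages of the closure $\overline{\mathcal S}$. Finally, $y$ lies on an $e$-dimensional component of $\overline{\mathcal S}$ exactly when the latter preimage has an $e$-dimensional component.
\end{proof}

The next lemma is the reason for imposing \eqref{E:dim}. It uses the following construction of Chai and Oort; see \cite[\S4.1]{CS}. Let $G$ and $G'$ be isoclinic $p$-divisible groups over $\Omega$, of slopes $s<s'$. There is a $p$-divisible group $\mathcal H(G,G')$, isoclinic of slope $s'-s$, whose rational Dieudonn\'e module is the internal Hom of those of $G$ and $G'$. It comes with closed immersions $\mathcal H(G,G')[p^a]\subseteq\underline{\Hom}(G[p^a],G'[p^a])$, which are functorial and compatible as $a$ varies.

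\begin{lem}\label{L:two}
A closed saturated subset $\mathcal S$ has dimension at least $2$ at each of its non-basic closed points.
\end{lem}

\begin{proof}
Let $y\in\mathcal S(\Omega)$ be non-basic. Choose $i$ and $\idp$ such that $\YY=A_{i,y}[\idp^\infty]$ is not isoclinic, and put $n=n_i\ge2$ and $f=[E_\idp:\rat_p]$. Since $\idp\neq\bar\idp$, any $\calo_\idp$-linear deformation of $\YY$ gives a deformation of $y$: take its dual at $\bar\idp$, and the constant deformation on the remaining factors.

Let $\YY''\subset\YY$ be the isoclinic part of largest slope $s''$, and set $\YY'=\YY/\YY''$. Choose an $\calo_\idp$-linear isogeny $\gamma:\YY'\to\prod_j\YY_j$, with $\YY_j$ isoclinic of slope $s_j<s''$. Write the heights of $\YY''$ and $\YY_j$ as $fr''$ and $fr_j$. Let $\mathcal H$ be the largest $p$-divisible subgroup of $\prod_j\mathcal H(\YY_j,\YY'')$ on which the two actions of $\calo_\idp$ agree. Its $j$-th factor has height $fr_jr''$. So $\mathcal H=\operatorname{Spf}\Omega[[t_1,\dots,t_e]]$, where
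\[
e=\sum_jfr_jr''(s''-s_j)=n\dim\YY''-r''\dim\YY .
\]
This integer is positive, and it is divisible by $n$ thanks to \eqref{E:dim}. Hence $e\ge2$.

Push out the sequences $0\to\YY_j[p^a]\to\YY_j\to\YY_j\to0$ along the universal homomorphisms over $\mathcal H[p^a]$. In the limit we obtain an $\calo_\idp$-linear extension $\xi$ of $\prod\YY_j$ by $\YY''$ over $\Omega[[t_1,\dots,t_e]]$, which is split at the closed point. At the geometric generic point $\xi$ splits up to isogeny, because the slopes are distinct; say it is killed there by $p^b$. Let $\mathcal Y$ be the Baer sum of $p^b\gamma^*\xi$ and the constant extension $\YY$. This is a deformation of $\YY$ whose geometric generic fiber is again isomorphic to $\YY$. Since $\mathcal S$ is closed and saturated, the classifying morphism $\spec\Omega[[t_1,\dots,t_e]]\to\calm_\Omega$ factors through $\mathcal S$.

It remains to show that the fiber of this morphism over $y$ is finite, for then $\dim_y\mathcal S\ge e$. Let $R$ be an Artinian quotient of the ring of the fiber, so that $\mathcal Y_R$ is the trivial deformation. By rigidity of homomorphisms of $p$-divisible groups, the trivialization is an isomorphism of extensions. Thus $p^b\gamma^*\xi_R=0$, and so $p^{b'}\xi_R=0$ for some $b'$ independent of $R$. Rigidity also gives $\Hom_R(\YY_j,\YY'')=0$, so the connecting maps
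\[
\Hom_R(\YY_j[p^a],\YY'')\longrightarrow\Ext^1_R(\YY_j,\YY'')
\]
are injective. Therefore $\spec R$ is contained in the finite scheme $\mathcal H[p^{b'}]$.
\end{proof}

\subsection{Hasse invariants}
Let $\mathcal A^*$ be the minimal compactification of $\mathcal A_{g,N}$ over $\Omega$, and let $\omega$ be its ample Hodge line bundle \cite[Ch.~V]{FC}. The Ekedahl--Oort stratum of a point of $\mathcal A_{g,N}$ is determined by the isomorphism class of $A[p]$. That of a boundary point with abelian part $A'$ and toric rank $b$ is determined in the same way by $\mu_p^b\times A'[p]\times(\integ/p)^b$ \cite{Oo01}. Let $\mathcal A^*_j$ be the union of the strata of codimension at least $j$, with its reduced structure.

Boxer \cite[\S\S1.4--1.6]{Box} proves that $\mathcal A^*_{j}$ is the zero locus of a section of a positive power of $\omega$ on $\mathcal A^*_{j-1}$; see also Goldring--Koskivirta \cite{GK}. Raising these sections to suitable powers and extending them, we obtain sections $h_1,\dots,h_m$ of one power of $\omega$ on $\mathcal A^*$, with no common zero, such that
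\[
\mathcal A^*_j=\{h_1=\dots=h_j=0\}.
\]

We also need a theorem of Oort \cite[Thm.~2.2]{Oo04}. For a $p$-divisible group with constant Newton polygon over an excellent $\Omega$-scheme, the locus where it is geometrically isomorphic to a given $p$-divisible group over $\Omega$ is closed.

\begin{pro}\label{P:curve}
Let $c\in\calm(\Omega)$ be a non-basic point satisfying the following condition.
\begin{itemize}
\item[$(*)$] If, for some $i$, the slopes $0$ and $1$ both occur in $A_{i,c}[\idp^\infty]$ for every $\idp$, then for every $\idp$ the remaining $n_i-2$ slopes are equal, and $A_{i',c}[\idp^\infty]$ is isoclinic for all $i'\ne i$.
\end{itemize}
Then there exist an integral variety $Z$ of dimension $d\ge2$, finite over $\mathcal A^*$, an open subset $Z^\circ\subseteq Z$, and a morphism $\phi:Z^\circ\to\calm_\Omega$ whose image contains $c$, such that:
\begin{enumerate}
\item each $A_i[\idp^\infty]$ has the same slopes at the generic point of $Z$ as at $c$;
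\item the curve $D_{d-1}$ defined by $h_1,\dots,h_m$ lies in $Z^\circ$ and maps into $\calm_0$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\mathcal C\subseteq\calm_\Omega$ be the locus where each $A_i[\idp^\infty]$, without extra structure, is geometrically isomorphic to $A_{i,c}[\idp^\infty]$. It is saturated, and it is locally closed by Oort's theorem. Let $d$ be the dimension of $\overline{\mathcal C}$ at $c$; by Lemmas \ref{L:sat} and \ref{L:two} we have $d\geq2$. Choose a $d$-dimensional component $Z'$ of $\overline{\mathcal C}$ through $c$. Let $Z$ be the normalization, in the function field of $Z'$, of the closure of its image in $\mathcal A^*$. The preimage $Z^\circ$ of $\mathcal A_{g,N}$ is the normalization of $Z'$, which gives a finite morphism $\phi$. Property (a) is clear.

\medskip
\noindent\textbf{Step 1.} \emph{The divisor $D_1$ lies in $Z^\circ$.}

We must show that every closed point $z\in Z\setminus Z^\circ$ lies in the same Ekedahl--Oort stratum as $\mathcal C$. Choose a map from $\spec R=\spec\Omega[[t]]$ to $Z$, sending the closed point to $z$ and the generic point $\eta$ into $\phi^{-1}(\mathcal C)$. The $A_{i,\eta}$ have semistable reduction. Let $A_i'/R$ be the abelian quotients of their Raynaud extensions \cite[Ch.~II--III]{FC}, let $A'=\prod A_i'$, and let $b>0$ be the total toric rank. Then
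\begin{equation}\label{E:raynaud}
\textstyle\prod_i A_{i,\bar\eta}[p^\infty]\cong\mu_{p^\infty}^b\times A'_{\bar\eta}[p^\infty]\times(\rat_p/\integ_p)^b .
\end{equation}

Some $A_i$ has a nonzero toric part. Its rational character group is a vector space over $E$, so it accounts for a slope $0$ and a slope $1$ at every $\idp$. By $(*)$, all the groups $A'_{i',\eta}[\idp^\infty]$ are then isoclinic, including for $i'=i$. By Grothendieck's specialization theorem, $A'/R$ has constant Newton polygon. Moreover, \eqref{E:raynaud} shows that $A'_{\bar\eta}[p^\infty]$ is the base change of a $p$-divisible group over $\Omega$. By Oort's theorem, the special fiber of $A'[p^\infty]$ is isomorphic to that same group. So $z$ and $\eta$ lie in the same stratum.

\medskip
\noindent\textbf{Step 2.} \emph{The curve $D_{d-1}$ maps into $\calm_0$.}

We construct closed saturated sets $\mathcal Z_i\supseteq\phi(D_i\cap Z^\circ)$ of dimension at most $d-i$. Let $\mathcal Z_0$ be the union of the $d$-dimensional components of $\overline{\mathcal C}$. Let $\mathcal S_j\subseteq\calm_\Omega$ be the preimage of $\mathcal A^*_{j-1}\setminus\mathcal A^*_j$, which is saturated. Given $\mathcal Z_i$, let $\mathcal Z_{i,j}$ be the union of the $(d-i)$-dimensional components of the closure of $\mathcal Z_i\cap\mathcal S_j$, and put
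\[
\mathcal Z_{i+1}=\bigcup_j\ (\mathcal Z_{i,j}\setminus\mathcal S_j)=\bigcup_j\ \mathcal Z_{i,j}\cap\{h_j=0\}.
\]
This set is closed, has dimension at most $d-i-1$, and is saturated by Lemma \ref{L:sat}. If $C$ is a component of $D_i$, then $\phi(C\cap Z^\circ)$ has dimension $d-i$ by Step 1, so it is a component of $\mathcal Z_{i,j(C)}$. Hence $\phi(\partial C)\subseteq\mathcal Z_{i+1}$, as required.

Finally $\mathcal Z_{d-1}$ has dimension at most one, so it is contained in the basic locus by Lemma \ref{L:two}.
\end{proof}

\section{Phantoms via tensor constructions}\label{S:4}

We now combine the two previous sections to prove Theorem \ref{T:B}.

\begin{proof}[Proof of Theorem \ref{T:B}]
Assume that $W$ is nonzero and effective of weight one. We must show that it is abelian. By Lemma \ref{L:perm}(a) we may replace $K$ by a finite extension at any time. After absorbing one-dimensional factors into $\chi$, we may assume $\dim\Sch_{\lambda_i}V_i>1$ for all $i$. Put $n_i=\dim V_i$.

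\medskip
\noindent\textbf{Step 1.} \emph{The representation $W$ is a summand of a stalk of a sheaf of the form \eqref{E:W}.}

For $\ff_q\subseteq K$, let $[\alpha]$ denote the character of $\gal(K)$ that factors through $\gal(\ff_q)$ and sends Frobenius to $\alpha$. A character that is lisse on a model takes this form over a finite extension \cite[Prop.~1.3.4]{Del80}. We may therefore write
\[
\det V_i=[\pi_i]^{n_i},\qquad L_i=V_i\otimes[\pi_i]^{-1},\qquad W=[\varpi]\otimes\textstyle\bigotimes_i\Sch_{\lambda_i}L_i .
\]
Then $\det W=[\varpi]^{\dim W}$. Since the $V_i$ and $W$ are effective of weight one, the $\pi_i$ and $\varpi$ are Weil $q$-numbers. By Honda's theorem \cite{Tate}, the characters $[\pi_i]$ and $[\varpi]$ are abelian over $\ff_q$.

Choose a large CM field $E$ containing an imaginary quadratic field in which $p$ splits. Lemma \ref{L:coeff} gives abelian varieties $A_i/K$ and $A_i^0,B_0/\ff_q$, with actions of $\calo_E$ and polarizations, such that
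\[
H^1_E(A_i)=V_i,\qquad H^1_E(A_i^0)=[\pi_i],\qquad H^1_E(B_0)=[\varpi].
\]
By \eqref{E:slopes}, the equality $\det V_i=[\pi_i]^{n_i}$ implies \eqref{E:dim}.

The $p$-primary part of the kernel of the polarization of $A_i$ is the product of two $\calo_E$-stable isotropic subgroups, one for each prime above $p$ in the quadratic field. Dividing by one of them makes the degree of the polarization prime to $p$. A further isogeny of degree prime to $p$ makes it principal, and preserves the action of an order $\calo$ as in \S\ref{S:moduli}. Choosing level structures, we obtain a point $c\in\calm(K)$.

Let $\LL=\bigotimes_i\Sch_{\lambda_i}\LL_i$, which is a hermitian system on $(\calm,\calm_0)$ by Lemma \ref{L:basic}. Define $\WW$ by \eqref{E:W}. Then $W$ is a direct summand of $\WW_{\ell,c}\otimes\ql$.

\medskip
\noindent\textbf{Step 2.} \emph{The slopes of $\WW_p$ at $c$ lie in $[0,1]$.}

These slopes are determined by those of the $A_i[\idp^\infty]$, so they can be computed at a closed point $x$ of a sufficiently small model. By \eqref{E:slopes} they are the numbers $v(\alpha)/v(q_x)$, where $\alpha$ is a Frobenius eigenvalue on $W$ and $v\mid p$. Both $\alpha$ and $\bar\alpha=q_x/\alpha$ are algebraic integers, which proves the assertion.

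\medskip
\noindent\textbf{Step 3.} \emph{The theorem holds if $c$ is basic, or if $c$ does not satisfy $(*)$.}

If $c$ is basic, then by Lemma \ref{L:basic} the $L_i$ become trivial over a finite extension. So $W$ becomes a sum of copies of $[\varpi]$.

Suppose instead that $(*)$ fails for the index $i$. For slopes $s_1\le\dots\le s_n$ and $1\le a\le n-1$, put $w_a=\sum_{j\le a}(s_{n+1-j}-s_j)$. Then $w_a\ge w_1$, and $w_a\geq w_1+s_{n-1}-s_2$ when $2\le a\le n-2$. The largest and smallest slopes of the Schur functor $\Sch_\lambda$, for $\lambda=(\lambda^1\ge\dots\ge\lambda^n)$, differ by
\begin{equation}\label{E:width}
\sum_{a=1}^{n-1}(\lambda^a-\lambda^{a+1})\,w_a .
\end{equation}
By Step 2, for each $\idp$ the sum of the numbers \eqref{E:width} over the $r$ factors is at most $1$. For the factor $i$ we have $w_1=1$ at every $\idp$. It follows that all the other $A_{i'}[\idp^\infty]$ are isoclinic, and that $\Sch_{\lambda_i}L_i=\bigwedge^aL_i$ for an $a$ with $w_a=1$ at every $\idp$. If $2\le a\le n_i-2$, this forces $s_2=s_{n_i-1}$, and $(*)$ would hold. So $a=1$ or $a=n_i-1$.

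By Lemma \ref{L:basic}, applied to one factor at a time, the $L_{i'}$ with $i'\ne i$ become trivial over a finite extension. Then $W$ is a sum of copies of $V\otimes[\alpha]$, where $V$ is one of the abelian representations $V_i$ and $V_i^\vee(-1)$, and $\alpha\in E$ is a monomial in $\varpi$, $\pi_i$ and $q$. Since $V$ already has the slopes $0$ and $1$ at every $\idp$, the number $\alpha$ is a unit at every $\idp$. It has absolute value one at all other places too, so it is a root of unity. Hence $W$ is abelian.

\medskip
\noindent\textbf{Step 4.} \emph{The remaining case.}

Apply Proposition \ref{P:curve} with $\Omega=\bar K$. By part (a) of that proposition and Step 2, the generic slopes of $\phi^*\WW_p$ lie in $[0,1]$. By part (b), Theorem \ref{T:crit} applies. We conclude that $\WW_{\ell,c}$ is abelian, and therefore so is $W$.
\end{proof}

\section{Phantoms via half twists of K3 surfaces}\label{S:5}

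In this section we apply Theorem \ref{T:crit} to K3 surfaces and complete the proof of Theorem \ref{T:A}. The next statement resembles the half twist of a Hodge structure with complex multiplication \cite{vG}, but it needs no endomorphisms of the K3 surface.

\begin{teo}\label{T:K3}
Let $p>2$, let $X/K$ be a non-ordinary K3 surface, and let $B_0/\ff_p$ be a supersingular elliptic curve. Then $H^2(X)(1)\otimes H^1(B_0)$ is abelian.
\end{teo}

\begin{proof}
We first recall the facts that we need. Consider a quadratic lattice of signature $(b,2)$, self-dual at $p$. Let $U/\ff_p$ be the special fiber of the associated GSpin Shimura variety, at a level that is hyperspecial at $p$ and sufficiently small away from $p$. It is smooth of dimension $b$, and it carries a Kuga--Satake abelian scheme $A$, say of dimension $g$. In the $\ell$-adic and crystalline realizations, $\End H^1(A/U)$ has a quadratic direct summand $\LL$ of rank $b+2$ \cite[\S4]{MP16}.
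\begin{enumerate}
\item For a suitable lattice with $b\ge19$, and after a finite extension of $K$, there is a point $c\in U(K)$ such that, in both realizations, $\LL_c$ is the sum of $H^2_{\rm prim}(X)(1)$ and a trivial object \cite{MP15}, \cite[\S\S4--5]{IIK}.
\item At a point of $U$, either $\LL_p$ has slopes $-1/k$, $0$, $1/k$, the outer ones with multiplicity $k\le(b+2)/2$, or $\LL_p$ is isoclinic. We say that the point has height $k$, respectively infinite height. Let $U_{\ge k}$ be the reduced locus of height at least $k$. Then $U_{\ge k+1}$ is the zero locus on $U_{\geq k}$ of a section $\eta_k$ of a positive power of the Hodge line bundle \cite{Ogus}.
\item On the locus $U_0$ of infinite height, $A$ is supersingular. At a point of $U_0(\bar\ff_p)$, the \emph{special} endomorphisms, namely those whose realizations lie in $\LL$, form a positive definite lattice of rank $b+2$ that spans both realizations \cite[\S5]{MP16}, \cite[\S7.2]{HP}.
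\item A power of the Hodge line bundle extends to an ample line bundle on the minimal compactification $U^*$. The boundary has dimension at most one, and the toric rank of $A$ along it is $g/2$ or $g$ \cite{MP19}.
\end{enumerate}

For a test scheme $\Sigma$ over $U_0$, let $\Lambda(\Sigma)$ be the lattice of special endomorphisms of $A_\Sigma$, with $p$ inverted. Since $A_\Sigma$ is supersingular, the argument of Lemma \ref{L:basic} shows that $\End(A_\Sigma)[1/p]$ is unchanged by specialization. Being special is a horizontal condition. It therefore follows from (c) that $\LL$ is a hermitian system on $(U,U_0)$, with $E=\rat$. Define $\WW$ by \eqref{E:W}. By (b), the slopes of $\WW_p$ lie in $[0,1]$ on $U_{\ge2}$.

The point $c$ lies in $U_{\ge2}$. Choose a geometric component of $U_{\ge2}$ through it, let $Z$ be the normalization of its closure in $U^*$, and let $Z^\circ$ be the preimage of $U$. Then $d=\dim Z\ge b-1$. The boundary of $Z$ has codimension at least two, so a power of $\eta_2$ extends to a section $h_1$ on $Z$.

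The spin representation shows that $A$ has $p$-rank $2g/2^k$ at a point of height $k$. For $k\ge3$ this is smaller than the toric ranks in (d), so $U_{\ge3}$ is closed in $U^*$. Consequently the zero locus of $h_1$, which has no component in the boundary, is exactly the preimage of $U_{\geq3}$ in $Z^\circ$.

Let $k_0=\lfloor(b+2)/2\rfloor$. By ampleness, powers of $\eta_3,\dots,\eta_{k_0}$ extend to sections $h_2,\dots,h_{k_0-1}$ on $Z$. Taking further powers, we may assume that all the $h_j$ are sections of one very ample line bundle, and we complete them to a list with no common zero. By induction, $D_i\subseteq\{h_1=\dots=h_i=0\}$. Since $d\ge k_0$, the curve $D_{d-1}$ lies in $Z^\circ$ and maps into $U_{\ge k_0+1}=U_0$. By Theorem \ref{T:crit}, $\WW_{\ell,c}$ is abelian, and we conclude by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
Set $H=H^{2n+1}(X)(n)$. Its Frobenius polynomials are independent of $\ell$, so it is effective for all $\ell\ne p$. By Proposition \ref{P:exact}, it suffices to show that $H$ is abelian for each $\ell$, since it is then also semisimple. By Lemma \ref{L:perm}(a) we may do so over a finite extension of $K$.

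By the K\"unneth formula, $H$ is then a direct sum of Tate twists of tensor products. Each factor in such a product is an exterior power of the first cohomology of an abelian variety, or the second cohomology of a K3 surface. A nonzero summand cannot involve the second cohomology of an ordinary K3 surface: the latter has slopes $0$ and $2$, whereas the slopes of $H$ lie in $[0,1]$. For a non-ordinary K3 surface, Theorem \ref{T:K3} shows that $H^2\otimes\ql$ is the twist of an abelian representation by a character. Each summand is therefore abelian, by Theorem \ref{T:B}.
\end{proof}

\section{Complements on the Tate coniveau filtration}\label{S:6}

We end with the proof of Theorem \ref{T:C}, in a more general form, and with some examples.

\begin{dfn}
Let $A/K$ be an abelian variety, and let $G$ be the identity component of the Zariski closure of the image of $\gal(K)$ in $\GL(H^1(A)\otimes\ql)$. We say that $A$ has \emph{full monodromy} if, for every $\ell\neq p$, there are irreducible $G$-constituents $V_1,\dots,V_r$ of $H^1(A)\otimes\ql$ such that $G^{\rm der}$ maps isomorphically onto $\prod G_i$, where each $G_i$ is $\SL(V_i)$ or $\Sp(V_i)$.
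\end{dfn}

\begin{teo}\label{T:C'}
Let $X$ be a power of an abelian variety $A/K$ with full monodromy. For each $n$ there is an abelian variety $J/K$ such that $H^1(J)\cong\coniveau_\ell^nH^{2n+1}(X)(n)$ for all $\ell\ne p$.
\end{teo}

\begin{proof}
The representation $H^{2n+1}(X)(n)$ is semisimple. By Proposition \ref{P:exact} it suffices to show that its effective $\ql$-constituents are abelian. By Lemma \ref{L:perm}(a) we may assume that $\gal(K)$ maps into $G$.

Let $V$ be an irreducible representation of $G$ that is effective of weight one. Its restriction to $G^{\rm der}$ is irreducible, with highest weight given by partitions $\lambda_1,\dots,\lambda_r$. The center of $G$ acts on each $V_i$ by scalars. Hence $V$ is contained in $W=\chi\otimes\bigotimes_i\Sch_{\lambda_i}V_i$ for some character $\chi$ of $G$.

We claim that the weights of $W$ lie in the convex hull of the weights of $V$. The central characters agree, and $\Sch_\lambda$ is irreducible for a special linear group, so we need only consider a factor $\Sp_{2g}$. There $\lambda$ has at most $g$ nonzero parts. A weight of $\Sch_\lambda$ has the form $(x_a-x_{2g+1-a})_{1\le a\le g}$, where $x\in\integ_{\geq 0}^{2g}$ lies in the convex hull of the permutations of $\lambda$. The sum of any $j$ of the numbers $|x_a-x_{2g+1-a}|$ is at most the sum of the $j$ largest parts of $\lambda$. These inequalities define the convex hull of the Weyl orbit of $\lambda$, which proves the claim.

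So for each Frobenius eigenvalue $\alpha$ on $W$, some power $\alpha^k$ is a product of $k$ eigenvalues on $V$. Thus $W$ is effective of weight one, and Theorem \ref{T:B} shows that $V$ is abelian.
\end{proof}

\begin{exa}
Let $A$ be the abelian variety at a generic point of a non-supersingular Newton stratum of $\mathcal A_{g,N}$. Its geometric monodromy is dense in $\Sp_{2g}$ \cite{Chai}, so Theorem \ref{T:C'} applies to all of its powers.

If the slopes of $A$ lie in $[\frac13,\frac23]$, then $A$ has a phantom in degree three. If the slopes are $0,\frac12,\dots,\frac12,1$, then it has a phantom $J_{2n+1}$ in every odd degree. In the latter case, for $3\le 2n+1\le g$, hard Lefschetz and the Tate--Zarhin--Mori theorem make $J_{2n-1}$ an isogeny factor of $J_{2n+1}$. The complementary factor has monodromy $\Sp_{2g}$, acting through its $(2n+1)$-st fundamental representation. This representation is not minuscule, so no family of complex abelian varieties has this monodromy.
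\end{exa}

\begin{rem}\label{R:limits}
For an arbitrary abelian variety $A/K$, an effective constituent of $H^{2n+1}(A)(n)$ need not lie in an effective representation of the shape treated in Theorem \ref{T:B}, because it may be cut out by Tate classes that do not come from endomorphisms and polarizations. To apply Theorem \ref{T:crit} to such a constituent, one would need an algebraic family that preserves those classes and reaches the basic locus. We do not construct such families here, so this case of \cite[Question 1.4]{ACV1} is not settled by the present paper.
\end{rem}

\begin{thebibliography}{ACV20}

\bibitem[ACV17]{ACV1} J.~Achter, S.~Casalaina-Martin and C.~Vial, \emph{On descending cohomology geometrically}, Compos. Math. \textbf{153} (2017).

\bibitem[ACV20]{ACV2} J.~Achter, S.~Casalaina-Martin and C.~Vial, \emph{Distinguished models of intermediate Jacobians}, J. Inst. Math. Jussieu \textbf{19} (2020).

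\bibitem[BS17]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[Box15]{Box} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015, arXiv:1507.05922.

\bibitem[B\"ul05]{Bul1} O.~B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[B\"ul08]{Bul2} O.~B\"ultel, \emph{PEL moduli spaces without $\mathbb C$-valued points}, arXiv:0808.4091.

\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[Cha05]{Chai} C.-L.~Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. \textbf{1} (2005).

\bibitem[D'A20]{DA} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

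\bibitem[dJ95]{dJ95} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).

\bibitem[dJ98]{dJ98} A.~J.~de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem[Del72]{Del72} P.~Deligne, \emph{Les intersections compl\`etes de niveau de Hodge un}, Invent. Math. \textbf{15} (1972).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Del82]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. \textbf{900}, Springer, 1982.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[vG01]{vG} B.~van Geemen, \emph{Half twists of Hodge structures of CM-type}, J. Math. Soc. Japan \textbf{53} (2001).

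\bibitem[GK19]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[vHS26]{vHS} P.~van Hoften and J.~Sempliner, \emph{A geometric Jacquet--Langlands correspondence for Shimura varieties}, arXiv:2609.08549.

\bibitem[HP17]{HP} B.~Howard and G.~Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. \textbf{153} (2017).

\bibitem[IIK21]{IIK} K.~Ito, T.~Ito and T.~Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Kat81]{Katz} N.~Katz, \emph{Serre--Tate local moduli}, Lecture Notes in Math. \textbf{868}, Springer, 1981.

\bibitem[KM74]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

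\bibitem[Kot92]{Kot} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[KP21]{KP} R.~Krishnamoorthy and A.~P\'al, \emph{Rank 2 local systems and abelian varieties}, Selecta Math. \textbf{27} (2021).

\bibitem[Laz16]{Laz} C.~Lazda, \emph{Incarnations of Berthelot's conjecture}, J. Number Theory \textbf{166} (2016).

\bibitem[Li26]{Li} N.~Li, \emph{The Tate conjecture for abelian fivefolds over finite fields}, arXiv:2609.06265.

\bibitem[MP15]{MP15} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015).

\bibitem[MP16]{MP16} K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. \textbf{152} (2016).

\bibitem[MP19]{MP19} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

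\bibitem[Maz14]{Maz} B.~Mazur, \emph{Open problems: Descending cohomology, geometrically}, Notices of the ICCM \textbf{2} (2014).

\bibitem[MB85]{MB} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque \textbf{129} (1985).

\bibitem[Ogu01]{Ogus} A.~Ogus, \emph{Singularities of the height strata in the moduli of K3 surfaces}, in Moduli of abelian varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001.

\bibitem[Oor01]{Oo01} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001.

\bibitem[Oor04]{Oo04} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Tat71]{Tate} J.~Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda)}, S\'em. Bourbaki, exp.~352, Lecture Notes in Math. \textbf{179}, Springer, 1971.

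\end{thebibliography}

\end{document}
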